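\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{prop*}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Invariants of curves of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 2$ we construct a list of invariants which separates all smooth curves of genus $g$ in characteristic $0$, whatever their gonality and automorphism group. The invariants are coefficients of determinants built from Wronskians and transvectants. Their number is polynomial in $g$, they can be evaluated with polynomially many field operations, and the curve can be recovered from their values at a polynomial cost. In particular, Teichm\"uller modular forms of weight $O(g^{22})$ separate the points of $M_g$, although generating the algebra of these forms requires superpolynomial weights.
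\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The $j$-invariant decides whether two elliptic curves are geometrically isomorphic. It is easy to compute from an equation, and an equation is easy to recover from it. Classical invariant theory provides analogues in genus $2$~\cite{igusa}, in genus $3$~\cite{shioda,dixmier,ohno} and for hyperelliptic curves of genus $4$~\cite{decimic}. Bouchet~\cite{bouchet} completed the case of genus $4$. He found $65$ invariants for the curves on a smooth quadric, and reduced the curves on a cone to $60$ invariants computed by Olive.
\medskip

The inverse problem is to reconstruct a curve from its invariants. It was studied by Mestre~\cite{mestre} in genus $2$, by Lercier and Ritzenthaler~\cite{LR} for hyperelliptic curves of genus $3$, and by Bouchet~\cite{bouchet2} for generic hypersurfaces and generic curves of genus $4$. The survey~\cite{survey} describes the current state of both problems. These works treat each type of projective model separately, and reconstruction requires further case distinctions for curves with automorphisms.
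\medskip

In arbitrary genus, separating invariants exist because the moduli space $M_g$ is quasi-projective. Mumford~\cite[Lecture II]{mumford-curves} describes three sources of them: theta constants, cross-ratios of higher Weierstrass points, and invariants of the Chow form. The first two involve a symmetrization over a finite group whose order is at least exponential in $g$. The third involves a special linear group whose rank grows with $g$, for which the general degree bounds~\cite{kemper} are exponential. Hess~\cite{hess} gave an algorithm which compares two given curves, but it does not produce functions on $M_g$. To our knowledge, no complete system of invariants with polynomially bounded weights was known.
\medskip

We construct such a system, valid on the whole of $M_g$, together with algorithms for evaluation and reconstruction. Several ingredients are borrowed. Describing a curve by the differential equation of a linear series goes back to Wilczynski~\cite{wilczynski}, and comparing curves through the relations between their differential invariants is the signature method (see~\cite{KRV}). Using covariants as bases is the idea behind~\cite{mestre,bouchet2}. Taking an extreme coefficient of a perturbed determinant resembles Canny's treatment of degenerate resultants~\cite{canny}. Finally, we specialize parameters with the test sequences of~\cite{HS,koiran}, in the spirit of~\cite{mulmuley}. The main new step is Proposition~\ref{prop:key}. It shows that certain determinants of polynomial size, regular on the whole moduli stack, contain the signature of every curve.
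\medskip

Section~\ref{sec:geometry} defines the signature and explains the difficulty, and Section~\ref{sec:tools} collects the tools. The invariants are constructed in Section~\ref{sec:main}. The algorithms are given in Section~\ref{sec:algo}, and lower bounds in Section~\ref{sec:lower}.
\bigskip

We now fix the notation. Throughout, $K$ is an algebraically closed field of characteristic $0$, and a curve is a smooth connected projective curve of genus $g\geq2$ over $K$. All implied constants are absolute. For a curve $C$ with canonical bundle $\omega$, we put $R_n=H^0(C,\omega^n)$ and $r_n=\dim R_n$. Thus $r_1=g$, and $r_n=(2n-1)(g-1)$ for $n\geq2$. An element of $R_a\otimes R_b$ is viewed as a section $F(p,q)$ on $C\times C$.

Let $\Mg$ be the moduli stack over $\mathbb{Q}$, let $\mathcal{R}_n$ be the vector bundle on $\Mg$ with fibre $R_n$, and let $\lambda_n=\det\mathcal{R}_n$. For a finitely supported sequence of integers $w=(w_n)_{n\geq1}$, write $\lambda^w=\bigotimes\lambda_n^{w_n}$. An \emph{invariant} of multiweight $w$ is a global section of $\lambda^w$. A \emph{covariant} of order $a$, resp.\ $(a,b)$, is a global section of $\mathcal{R}_a\otimes\lambda^w$, resp.\ $\mathcal{R}_a\otimes\mathcal{R}_b\otimes\lambda^w$. We also allow finite sums over several multiweights, and call the summands homogeneous components.

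A \emph{frame} $\eps$ of $C$ is the choice of a generator $\eps_n$ of $\det R_n$ for each $n$. A basis of $R_n$ is \emph{unimodular} if its exterior product is $\eps_n$. On a framed curve, an invariant $I$ has a value $I(C,\eps)\in K$, and a covariant has a value in $R_a$ or $R_a\otimes R_b$. Replacing each $\eps_n$ by $\rho_n^{-1}\eps_n$ multiplies a value of multiweight $w$ by $\prod\rho_n^{w_n}$.
\medskip

We fix Mumford's isomorphisms $\lambda_n\simeq\lambda_1^{6n^2-6n+1}$ (see~\cite[Theorem 5.10]{mumford-stab} and~\cite{deligne}). An invariant of multiweight $w$ is then a section of $\lambda_1^d$, that is, a Teichm\"uller modular form, of \emph{weight}
\[d=\sum_n(6n^2-6n+1)w_n\,.\]
A frame is \emph{normalized} if $\eps_n=\eps_1^{6n^2-6n+1}$ for all $n$. We write $I(C)$ for the value at a chosen normalized frame.

We denote by $\Gamma$ the group of automorphisms of $C$ which act trivially on $\det R_1$. By Mumford's isomorphisms it preserves every frame, so \emph{the values of all covariants are fixed by $\Gamma$}. Hurwitz's bound gives $|\Gamma|\leq84(g-1)$.
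\medskip

For algorithms, a curve is given by a \emph{presentation}: the power series expansions of a basis of $R_1$ in a local parameter at some point. Only $g^{O(1)}$ coefficients are ever read. We count field operations, including tests for zero. Our results are the following.

\begin{theorem*}[see Theorems~\ref{thm:main}, \ref{thm:eval} and~\ref{thm:rec}]
For every $g\geq2$, Definition~\ref{def:inv} gives homogeneous invariants $I_1,\ldots,I_N$, with $N=g^{O(1)}$ and with weights $d_j=O(g^{22})$, which have the following properties.
\begin{enumerate}
\item Two curves of genus $g$ are isomorphic if and only if they have frames at which all the $I_j$ take the same values.
\item From a presentation of $C$, one computes a frame $\eps$ and all the values $I_j(C,\eps)$ with $g^{O(1)}$ field operations.
\item From the values $I_j(C,\eps)$ at any framed curve, one computes equations for $C$ with $g^{O(1)}$ field operations and the adjunction of one root of a polynomial of degree $O(g^6)$.
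\end{enumerate}
\end{theorem*}

\begin{cor*}[see Corollary~\ref{cor:forms}]
Two curves $C,C'$ are isomorphic if and only if there is $\rho\in K^\times$ such that $I_j(C')=\rho^{d_j}I_j(C)$ for all $j$. For $g\geq3$, the $I_j$ of positive weight define an injective morphism from $M_g$ to a weighted projective space.
\end{cor*}

In small genus, curves are classified by computing generators of an algebra of invariants. For the algebra of Teichm\"uller modular forms, this route cannot give polynomial weights.

\begin{prop*}[see Proposition~\ref{prop:lower}]
Every set of homogeneous generators of the algebra of Teichm\"uller modular forms of genus $g$ contains a form of weight at least $\exp\big((1+o(1))\sqrt{2g\log g}\big)$.
\end{prop*}

\section{Geometry of the problem}\label{sec:geometry}

Let $(C,\eps)$ be a framed curve, and let $x\in K(C)$ be a non-constant function, of degree $\delta$. For $f\in R_n$ we put
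\[f^{[i]}=\Big(\frac{d}{dx}\Big)^i\Big(\frac{f}{dx^n}\Big)\in K(C)\,.\]
Let $f_1,\ldots,f_g$ be a unimodular basis of $R_1$, and let $\theta$ be an indeterminate. We define
\begin{equation}\label{eq:y}
y=\det\big(f_1^{[i]},\ldots,f_g^{[i]},\theta^i\big)_{0\leq i\leq g}=\sum_{i=0}^gy_i\theta^i\in K(C)[\theta]\,.
\end{equation}
The coefficient $y_g$ is the Wronskian of the functions $f_j/dx$, so it is not zero. These functions form a basis of solutions of the equation
\begin{equation}\label{eq:ode}
\sum_{i=0}^gy_i\,\frac{d^i\phi}{dx^i}=0\,.
\end{equation}

\begin{definition}
The \emph{signature} of $(C,\eps,x)$ is the norm
\[\chi(x,\theta,z)=N_{K(C)/K(x)}(z-y)\in K(x)[\theta,z]\,.\]
It is monic of degree $\delta$ in $z$.
\end{definition}

\begin{lemma}\label{lem:field}
The field $K(C)$ is generated over $K(x)$ by $f_1/dx,\ldots,f_g/dx$.
\end{lemma}

\begin{proof}
If $C$ is not hyperelliptic, the ratios $f_i/f_j$ generate $K(C)$. Otherwise they generate the subfield of index $2$ fixed by the hyperelliptic involution. This involution either moves $x$, or fixes $x$ and changes the sign of $f_1/dx$.
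\end{proof}

\begin{prop}\label{prop:signature}
\leavevmode
\begin{enumerate}
\item If $(C,\eps,x)$ and $(C',\eps',x')$ have the same signature, then there is an isomorphism $\gamma:C\to C'$ with $\gamma^*\eps_1'=\eps_1$.
\item If $x$ is fixed by $\Gamma$, then $\chi=\chi_0^{|\Gamma|}$, where $\chi_0$ is monic and squarefree in $z$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $K(x')$ with $K(x)$, and let $\Omega$ be an algebraic closure of this field. The derivation $d/dx$ extends uniquely to $\Omega$, with field of constants $K$. We have $\chi=\prod_\iota(z-\iota(y))$, where $\iota$ runs over the $K(x)$-embeddings of $K(C)$ in $\Omega$.

Suppose that $\iota(y)=\iota'(y')$ for embeddings $\iota$ of $K(C)$ and $\iota'$ of $K(C')$. Then $\iota(R_1/dx)$ and $\iota'(R_1'/dx')$ are the solution space of the same equation~\eqref{eq:ode}. By Lemma~\ref{lem:field}, $\iota$ and $\iota'$ have the same image. Hence $\iota'=\iota\circ\gamma^*$ for an isomorphism $\gamma:C\to C'$ with $\gamma^*x'=x$ and $\gamma^*y'=y$. If $\gamma^*\eps_1'=\rho\,\eps_1$, then $\gamma^*y_g'=\rho\,y_g$ by~\eqref{eq:y}. Thus $\rho=1$, which proves (1).

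If $\Gamma$ fixes $x$, then it fixes $y$ and acts freely on the embeddings $\iota$. The previous paragraph, with $C'=C$, shows that distinct orbits give distinct roots $\iota(y)$. This proves (2).
\end{proof}

We will take $x=s_1/s_0$, where $s_0,s_1$ are covariants of the same order. The signature then depends only on $(C,\eps)$, but its coefficients are not invariants. Indeed, the degree $\delta$ drops on the curves where $s_0$ and $s_1$ have common zeros. The resultant which computes $\chi$ for a curve without such zeros vanishes identically when they appear. This happens for every hyperelliptic curve, since all the Wronskians vanish at its Weierstrass points.

We will therefore replace the resultant by the determinant of a covariant $F(p,q)$ restricted to $T\times T$, where $T$ is a member of the pencil. This determinant can be non-zero even if $F$ vanishes at all pairs of base points, because $F$ can pair the base points with moving points.

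\section{Preliminaries}\label{sec:tools}

\subsection{Transvectants and Wronskians}

Let $t$ be a local parameter. The \emph{transvectant} of $f=\phi\,dt^a\in R_a$ and $h=\psi\,dt^b\in R_b$ is
\[(f,h)_1=(a\phi\psi'-b\phi'\psi)\,dt^{a+b+1}\in R_{a+b+1}\,.\]
Let $n\geq2$, and let $(\phi_j\,dt^n)_j$ be a unimodular basis of $R_n$. The \emph{Wronskian} $W_n$ is given locally by the determinant with rows $(\phi_j^{(i)})_j$ for $0\leq i<r_n$. The \emph{two-point Wronskian} $U_n(p,q)$ is given by the determinant with rows
\[\big(\phi_j^{(i)}(p)\big)_j\ \text{ for }0\leq i<r_n-g\,,\qquad\big(\phi_j^{(i)}(q)\big)_j\ \text{ for }0\leq i<g\,.\]
A change of local parameter acts triangularly on these rows, and all three constructions make sense in families. Hence $W_n$ and $U_n$ are covariants, with $\lambda^w=\lambda_n^{-1}$. The order of $W_n$ is $nr_n+\binom{r_n}{2}=(2n-1)^2\binom g2$. The order of $U_n$ is $(a_n,b_n)$, where
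\[a_n=n(r_n-g)+\binom{r_n-g}{2}\,,\qquad b_n=ng+\binom g2\,.\]
It will be essential that $a_n$ is quadratic in $n$, whereas $b_n$ is linear.

\begin{lemma}\label{lem:wronskian}
Let $n\geq2$ and $p\in C$. Then $W_n$ vanishes at $p$ to order at most $g^2$, and $U_n(p,\cdot)$ is not identically zero.
\end{lemma}

\begin{proof}
Put $r=r_n$, and let $v_0<\dots<v_{r-1}$ be the orders of vanishing at $p$ of the elements of $R_n$. In characteristic $0$, the order of $W_n$ at $p$ is $\sum(v_i-i)$. Since $\deg\omega^n=r+g-1$, we have $v_i-i\leq g$. The bundle $\omega^n(-(r-g)p)$ has degree $2g-1$, so its space of sections has dimension $g$. Hence $v_i=i$ for $i<r-g$, which gives the first claim.

Now take a basis of $R_n$ with orders $v_0,\ldots,v_{r-1}$ at $p$. The matrix defining $U_n(p,q)$ is block triangular. Its determinant is a non-zero constant times the Wronskian at $q$ of the last $g$ basis vectors.
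\end{proof}

\subsection{A bordered determinant}

Let $\sigma\geq1$, $\Delta=(2g-2)\sigma$ and $\alpha,\beta\geq\sigma+2$. Let $s\in R_\sigma$ and $F\in R_\alpha\otimes R_\beta$. In unimodular bases, let $[F]$ be the $r_\alpha\times r_\beta$ matrix of $F$, and let $[s]_\alpha$ be the matrix of the multiplication $s:R_{\alpha-\sigma}\to R_\alpha$. Since $r_\alpha-r_{\alpha-\sigma}=r_\beta-r_{\beta-\sigma}=\Delta$, we can define
\[\mathcal{D}(s,F)=\det\begin{pmatrix}[F]&[s]_\alpha\\ {}^t[s]_\beta&0\end{pmatrix}.\]
This is the determinant of a map $R_\beta^*\oplus R_{\alpha-\sigma}\to R_\alpha\oplus R_{\beta-\sigma}^*$. Over $\Mg$, it is therefore a polynomial map with values in
\begin{equation}\label{eq:border}
\lambda_\alpha\otimes\lambda_{\alpha-\sigma}^{-1}\otimes\lambda_\beta\otimes\lambda_{\beta-\sigma}^{-1}\,.
\end{equation}
It is homogeneous of degree $r_{\alpha-\sigma}+r_{\beta-\sigma}$ in $s$ and of degree $\Delta$ in $F$. In particular, it turns covariants into invariants.

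\begin{lemma}\label{lem:border}
Suppose that $s\neq0$, and view $T=\dv(s)$ as a finite scheme. Let
\[\overline F:H^0(T,\omega^\beta)^*\longrightarrow H^0(T,\omega^\alpha)\]
be the map given by the restriction of $F$ to $T\times T$, and fix bases of these two spaces. Then $\mathcal{D}(s,F)=\kappa\det\overline F$, where $\kappa\in K^\times$ does not depend on $F$.
\end{lemma}

\begin{proof}
We have $H^0(T,\omega^\alpha)=R_\alpha/sR_{\alpha-\sigma}$, because $H^1(C,\omega^{\alpha-\sigma})=0$. Lift the given basis to $R_\alpha$, and complete it with $s$ times a basis of $R_{\alpha-\sigma}$. Do the same for $\beta$. In these bases the bordered determinant is $\pm\det\overline F$, and the change of bases does not depend on $F$.
\end{proof}

\subsection{Test sequences}

Our determinants will contain parameters, which we specialize to a fixed list of values. The next lemma is an instance of Koiran's construction~\cite{koiran} of the test sequences of Heintz and Schnorr~\cite{HS}. We include a proof in order to have explicit values.

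For an integer $M\geq2$, put
\[\nu=M^3,\qquad H=(M+1)^M,\qquad L=H^{\nu+1}\big(2(\nu+1)M\big)^\nu+1,\qquad\Lambda=L^{\nu+1}.\]
Let $e$ be the least integer with $2^e>4\Lambda^2$, so that $e=M^{O(1)}$. For $0\leq i\leq\nu$, we define
\[z_i=2^{2^{(i+1)e}},\qquad\xi^{(i)}=\big(z_i^{(M+1)^l}\big)_{0\leq l<M}\in\mathbb{Z}^M.\]
Repeated squaring produces these points with $M^{O(1)}$ multiplications.

\begin{lemma}\label{lem:test}
Let $A_0,\ldots,A_{M-1}$ be square matrices over $K$, all of the same size, which is at most $M$. If the polynomial $\det(\sum\xi_lA_l)$ is not zero, then it is non-zero at one of $\xi^{(0)},\ldots,\xi^{(\nu)}$.
\end{lemma}

\begin{proof}
The substitution $\xi_l=Z^{(M+1)^l}$ gives a non-zero polynomial in $Z$, of degree $d<H$. Suppose that it vanishes at every $z_i$, so that $d\geq1$.

Form the same polynomial for matrices whose entries are indeterminates $\mathbf{a}$; there are at most $\nu$ of them. Let $P=\sum_{j\leq d}p_j(\mathbf{a})Z^j$ be its truncation in degree $d$. Write $\|\cdot\|$ for the sum of the absolute values of the coefficients. Then $\deg p_j\leq M$ and $\|P\|\leq M!\,M^M\leq H^2$. For $0\leq j<L$, pseudo-division gives $\pi_j\in\mathbb{Z}[\mathbf{a},Z]$ with
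\[\pi_j\equiv p_d^LZ^j\pmod P,\qquad\deg_Z\pi_j<d,\qquad\deg_{\mathbf{a}}\pi_j\leq LM,\qquad\|\pi_j\|\leq H^{2L}.\]
The $\Lambda$ products $\prod_{i=0}^\nu\pi_{j_i}(\mathbf{a},Z_i)$ involve at most $H^{\nu+1}(2(\nu+1)LM)^\nu<\Lambda$ monomials, and their coefficients are bounded by $L^{2L}$. By Cramer's rule they satisfy a non-trivial linear relation, with integer coefficients $q_{j_0\ldots j_\nu}$ bounded by $(\Lambda L^{2L})^\Lambda$. The polynomial $Q=\sum q_{j_0\ldots j_\nu}Z_0^{j_0}\cdots Z_\nu^{j_\nu}$ satisfies $\|Q\|\leq2^{4\Lambda^2}<z_0$.

Specialize $\mathbf{a}$ to the entries of the $A_l$, and $Z_i$ to $z_i$. Since $p_d$ does not vanish, the relation gives $Q(z_0,\ldots,z_\nu)=0$. Thus $z_0$ is a root of $Q(Z,Z^{2^e},\ldots,Z^{2^{\nu e}})$, which is non-zero because $L\leq2^e$. So $z_0$ divides a non-zero coefficient of $Q$. This contradicts $\|Q\|<z_0$.
\end{proof}

\subsection{Teichm\"uller modular forms}

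The following facts are standard. We use them only in Corollary~\ref{cor:forms} and Section~\ref{sec:lower}.

\begin{lemma}\label{lem:satake}
Let $g\geq3$. Teichm\"uller modular forms of negative weight vanish, and those of weight $0$ are constant. All of them extend to the stack $\overline{\mathcal{M}}_g$ of stable curves. At each stable curve, some form of positive weight is non-zero.
\end{lemma}

\begin{proof}
Let $M_g^*$ be the normalization of the Satake compactification of $M_g$ (see~\cite[Section 2.C]{HM}). It is projective, and the complement of $M_g$ has codimension at least $2$. A positive power of $\lambda_1$ on $\overline{\mathcal{M}}_g$ is the pullback of an ample line bundle on $M_g^*$. By normality, a power of any form extends to $M_g^*$, and so the form itself extends to the smooth stack $\overline{\mathcal{M}}_g$. The other claims follow from ampleness.
\end{proof}

\section{A separating set of invariants}\label{sec:main}

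We proceed in four steps:
\begin{enumerate}
\item Construction of a pencil of covariants whose base locus is small on every curve,
\item Construction of covariant bases of the spaces $R_n$, depending on a moving point,
\item Definition of determinants $\Phi$, whose coefficients are the invariants,
\item Proof that a leading coefficient of some $\Phi$ gives the signature.
\end{enumerate}

\subsection{A pencil with a small base locus}

Let $k$ be the least odd positive integer with $k^2\geq84g^3$. We put
\[s_0=W_3^{k^2},\qquad s_1=W_{(5k+1)/2}\,,\qquad\sigma=25k^2\binom g2,\qquad\Delta=(2g-2)\sigma\,.\]
Both $s_0$ and $s_1$ have order $\sigma$. We have $\sigma\asymp g^5$ and $\Delta\asymp g^6$.

On a framed curve, let $B$ be the greatest common divisor of $\dv(s_0)$ and $\dv(s_1)$. From now on,
\[x=s_1/s_0\,,\qquad\delta=\deg x=\Delta-\deg B\,,\]
and $y$ and $\chi$ refer to this function $x$, which is fixed by $\Gamma$.

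\begin{lemma}\label{lem:base}
On every curve, $x$ is not constant and $\delta\geq|\Gamma|\deg B$.
\end{lemma}

\begin{proof}
The divisor $B$ is supported on the zeros of $W_3$, of which there are at most $\Delta/k^2$. Its multiplicities are at most $g^2$, by Lemma~\ref{lem:wronskian} applied to $s_1$. Hence $\deg B\leq\Delta/(84g)$. It follows that $\delta>0$ and $\delta\geq(84g-1)\deg B$.
\end{proof}

\subsection{Covariant functions}

Let $J=\sigma^{-1}(s_0,s_1)_1$. This covariant has order $2\sigma+1$, and $dx=J/s_0^2$. In particular $J$ is non-zero on every curve.

\begin{definition}
A \emph{covariant function of level $l$} is a quotient $P(q)/J(q)^l$, where $P$ is a covariant of order $l(2\sigma+1)$. A covariant function of level $l$ \emph{with values in $R_n$} is a quotient $P(p,q)/J(q)^l$, where $P$ is a covariant of order $(n,l(2\sigma+1))$.
\end{definition}

Levels add in products, and a function of level $l$ also has every level greater than $l$. For $f\in R_n$, the quotient rule gives $f^{[i]}=P_i(f)/J^{n+2i}$, where
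\begin{equation}\label{eq:numerators}
P_0(f)=s_0^{2n}f\,,\qquad P_{i+1}(f)=\frac{1}{2\sigma+1}\,s_0^2\,\big(J,P_i(f)\big)_1\,.
\end{equation}
These formulas are linear in $f$ and define maps of vector bundles on all of $\Mg$. So a determinant formed from the $f_j^{[i]}$, for a unimodular basis $(f_j)$, is a covariant function. We use three kinds of covariant functions.

\begin{itemize}
\item[$-$] The coefficients of $y$ have level $g(2g+1)$.

\item[$-$] Let $(f_j)$ be a unimodular basis of $R_n$, and let $0\leq i<r_n$. In the matrix $\big(f_j^{[l]}(q)\big)$, whose rows are indexed by $0\leq l<r_n$, replace row $i$ by $(f_j(p))_j$. Let $E_{n,i}(p,q)$ be the determinant. It has values in $R_n$ and level $r_n(n+2r_n)$. If $s_0$, $J$ and $W_n$ do not vanish at $q$, then the original matrix is invertible, so \emph{the sections $E_{n,i}(\cdot,q)$ form a basis of $R_n$}.

\item[$-$] For $m\geq2$, the function $u(p,q)=U_m(p,q)/dx(q)^{b_m}$ has values in $R_{a_m}$ and level $b_m$.
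\end{itemize}

We now fix $m$. Let $\bar n=\sigma+84g$, and let $\mathcal{I}$ be the set of integers $n$ with $\sigma+2\leq n\leq\bar n$. Put
\[\ell=b_m+r_{\bar n}(\bar n+2r_{\bar n})+\Delta g(2g+1)\,.\]
We take for $m$ the least integer $\geq2$ such that
\begin{equation}\label{eq:m}
a_m\geq(2\sigma+1)(\ell+\sigma)\,.
\end{equation}
It exists, since $a_m\asymp m^2g^2$ while the right side is $O(mg^6+g^{17})$. Writing $a=a_m$, we get
\[m=O(g^{15/2})\,,\qquad\ell=O(g^{12})\,,\qquad a=O(g^{17})\,.\]

Every integer $b\geq a$ can be written uniquely as $i\sigma+j(2\sigma+1)$ with $1\leq i\leq2\sigma+1$. By~\eqref{eq:m}, we have $j\geq\ell$. Thus
\[\Pi_b=s_0^iJ^j\]
is a covariant of order $b$ which is divisible by $s_0J^\ell$.

\subsection{Definition of the invariants}

Let $n,n'\in\mathcal{I}$, and put $\alpha=a+n$ and $\beta=a+n'$. With indeterminates $\eta=(\eta_{ij0},\eta_{ij1})$, we define
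\begin{equation}\label{eq:X}
X_{n,n'}(\eta;p,q)=\Pi_\beta(q)\sum_{i=0}^{r_n-1}\sum_{j=0}^{\Delta-1}\big(\eta_{ij0}\,u(p,q)+\eta_{ij1}\,\Pi_a(p)\big)\,E_{n,i}(p,q)\,y(q)^j\,.
\end{equation}
Each term of the sum has level $\ell$, even after one more multiplication by $y(q)$. Hence $X_{n,n'}$ and $y(q)X_{n,n'}$ are polynomials in $\eta$ and $\theta$ whose coefficients are covariants of order $(\alpha,\beta)$. Both are divisible by $s_0(q)$.

Take a second set of indeterminates $\eta'$, and put
\[X(p,q)=X_{n,n'}(\eta;p,q)\,,\qquad Y(p,q)=X_{n',n}(\eta';q,p)\,.\]
Both have order $(\alpha,\beta)$. The list $\xi=(\eta,\eta')$ has at most $M=4\Delta r_{\bar n}$ entries, and we number them $\xi_0,\xi_1,\ldots$ lexicographically. With further indeterminates $c,z,\mu$, we define
\begin{equation}\label{eq:Phi}
\Phi_{n,n'}(\xi;c,\theta,z,\mu)=\mathcal{D}\Big(s_1-cs_0\,,\ Y+\mu\big(z-y(q)\big)X\Big)\,.
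\end{equation}
This is a polynomial whose coefficients are invariants.

\begin{definition}\label{def:inv}
Let $\xi^{(0)},\ldots,\xi^{(M^3)}$ be the points of Lemma~\ref{lem:test}. The invariants $I_1,\ldots,I_N$ are the homogeneous components of the coefficients of the polynomials
\[\Phi_{n,n'}(\xi^{(i)};c,\theta,z,\mu)\,,\qquad n,n'\in\mathcal{I},\quad0\leq i\leq M^3.\]
\end{definition}

\begin{lemma}\label{lem:weights}
We have $N=g^{O(1)}$, and the $I_j$ have weight $O(g^{22})$.
\end{lemma}

\begin{proof}
The covariants $s_0$, $s_1$ and $J$ have weight $O(k^2)=O(g^3)$. By~\eqref{eq:numerators}, $P_i(f)$ has degree $2n+3i$ in $s_0$ and $J$. So the numerators of $u$, of $E_{n,i}$ and of $y^j$ for $j\leq\Delta$ have weights $O(m^2+\bar n^2+\Delta+\ell g^3)=O(g^{15})$. Each $\Pi_b$ which occurs is a product of at most $b/\sigma=O(g^{12})$ factors $s_0$ or $J$. Hence all the components of the second argument of $\mathcal{D}$ in~\eqref{eq:Phi} have weight $O(g^{15})$. The line bundle~\eqref{eq:border} has weight $O(\sigma(\alpha+\beta))$. The weights in $\Phi_{n,n'}$ are therefore
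\[O\big(\sigma(\alpha+\beta)\big)+O\big((r_\alpha+r_\beta)g^3\big)+O\big(\Delta g^{15}\big)=O(g^{22})\,.\]

The multiweights in $\Phi_{n,n'}$ are supported on the indices
\begin{equation}\label{eq:indices}
1,\quad3,\quad(5k+1)/2,\quad m,\quad n,\quad n',\quad\alpha,\quad\beta,\quad\alpha-\sigma,\quad\beta-\sigma\,.
\end{equation}
The same count bounds their entries by $g^{O(1)}$, and the degrees in $c,\theta,z,\mu$ are also $g^{O(1)}$. With at most ten indices and four variables, each of the $g^{O(1)}$ polynomials of Definition~\ref{def:inv} contributes $g^{O(1)}$ invariants.
\end{proof}

\subsection{The leading coefficient of $\Phi$}

In this subsection we fix a framed curve, and covariants stand for their values. Call $c\in K$ \emph{good} if the following conditions hold:
\begin{itemize}
\item[$-$] the fibre $S=x^{-1}(c)$ consists of $\delta$ distinct points, on which $\Gamma$ acts freely;
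\item[$-$] the sections $s_0$, $J$, $W_n$ for $n\in\mathcal{I}$, and $U_m(p,\cdot)$ for $p\in B$, have no zero on $S$.
\end{itemize}
By Lemma~\ref{lem:wronskian}, all but finitely many $c$ are good. For such a $c$, the scheme $T=\dv(s_1-cs_0)$ is the disjoint union of $B$ and $S$. Moreover $y$ is regular on $S$, and
\begin{equation}\label{eq:chi}
\chi(c,\theta,z)=\prod_{q\in S}\big(z-y(q)\big)\,.
\end{equation}
Call $(c,\theta)\in K^2$ \emph{good} if $c$ is good and $y$ takes distinct values on the $\Gamma$-orbits of $S$. Good pairs exist: by Proposition~\ref{prop:signature}(2), the polynomial~\eqref{eq:chi} has $\delta/|\Gamma|$ distinct roots for general $(c,\theta)$.

\begin{lemma}\label{lem:interpolation}
Let $(c,\theta)$ be good, and let $n,n'\in\mathcal{I}$. Every $\Gamma$-invariant element of $H^0(T,\omega^\alpha)\otimes H^0(S,\omega^\beta)$ is the restriction of $X_{n,n'}(\eta)$ to $T\times S$, for some value of $\eta$.
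\end{lemma}

\begin{proof}
Let $q_1,\ldots,q_v$ represent the orbits of $S$. An invariant element is determined by its restrictions to the schemes $T\times\{q_l\}$, and $X_{n,n'}(\eta)$ is invariant. So it suffices to show that its $v$ restrictions can be prescribed arbitrarily.

The numbers $y(q_l)$ are distinct, and $v\leq\Delta$. By Lagrange interpolation, the sums $\sum_j\eta_{ij0}\,y(q_l)^j$ and $\sum_j\eta_{ij1}\,y(q_l)^j$ take arbitrary values, independently for all $i$ and $l$. The $E_{n,i}(\cdot,q_l)$ form a basis of $R_n$, and $\Pi_\beta(q_l)\neq0$. Hence we can arrange that
\[X_{n,n'}(\eta;\cdot,q_l)/\Pi_\beta(q_l)=u(\cdot,q_l)\,h_l+\Pi_a\,h_l'\qquad(1\leq l\leq v)\]
for arbitrary $h_l,h'_l\in R_n$.

The section $u(\cdot,q_l)$ has no zero on $B$, and $\Pi_a$ has no zero on $S$. Together they generate $\omega^a$ on $T$. Finally, $R_n\to H^0(T,\omega^n)$ is surjective because $n\geq\sigma+2$. So the right side restricts to an arbitrary element of $H^0(T,\omega^\alpha)$.
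\end{proof}

\begin{prop}\label{prop:key}
Let $A_{n,n'}(\xi;c,\theta)$ be the coefficient of $\mu^\delta z^\delta$ in $\Phi_{n,n'}$.
\begin{enumerate}
\item For all $n,n'\in\mathcal{I}$, the polynomial $\Phi_{n,n'}$ has degree at most $\delta$ in $\mu$, and the coefficient of $\mu^\delta$ is $A_{n,n'}(\xi;c,\theta)\,\chi(c,\theta,z)$.
\item There exist $n,n'\in\mathcal{I}$ and $0\leq i\leq M^3$ such that $A_{n,n'}(\xi^{(i)};c,\theta)\neq0$ in $K[c,\theta]$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c$ be good. The decomposition $T=B\sqcup S$ gives decompositions of $\Gamma$-modules
\[V=H^0(T,\omega^\alpha)=V_B\oplus V_S\,,\qquad V'=H^0(T,\omega^\beta)^*=V'_B\oplus V'_S\,.\]
The space $V'_S$ has a basis $(e_q)_{q\in S}$, where $e_q$ is the evaluation at $q$ of $f/dx^\beta$.
\medskip

(1) Let $F=Y+\mu(z-y(q))X$. Since $X$ and $y(q)X$ are divisible by $s_0(q)$, they vanish on the scheme $T\times B$. Hence the map $\overline F:V'\to V$ satisfies
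\[\overline F|_{V'_B}=\overline Y|_{V'_B}\,,\qquad\overline F(e_q)=\overline Y(e_q)+\mu\big(z-y(q)\big)\overline X(e_q)\,.\]
Let $G_\xi:V'\to V$ be the map which equals $\overline Y$ on $V'_B$ and $\overline X$ on $V'_S$. We apply Lemma~\ref{lem:border}. Only $\delta$ columns of $\overline F$ contain $\mu$, so $\Phi_{n,n'}$ has degree at most $\delta$ in $\mu$. The coefficient of $\mu^\delta$ is
\[\kappa\,\det(G_\xi)\prod_{q\in S}\big(z-y(q)\big)\,.\]
Thus $A_{n,n'}=\kappa\det G_\xi$, and by~\eqref{eq:chi} the claim holds for every good $c$. It therefore holds identically.
\medskip

(2) Fix a good pair $(c,\theta)$. The set $\mathcal{I}$ contains at least $|\Gamma|$ consecutive integers, so we can choose $n,n'$ such that
\[\alpha+\beta-\sigma-1=d\,|\Gamma|\]
for some integer $d\geq1$. The map $G_\xi$ is linear in $\xi$, and its size is $\Delta\leq M$. By Lemma~\ref{lem:test}, it suffices to find one $\xi$, with entries in $K$, for which $G_\xi$ is invertible.

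We first show that $V'\simeq V$ as $\Gamma$-modules. The pairing
\[H^0(T,\omega^{\sigma+1-\beta})\times H^0(T,\omega^\beta)\longrightarrow K\,,\qquad(f,h)\longmapsto\sum_{p\in T}\operatorname{Res}_p\frac{fh}{s_1-cs_0}\]
is perfect and $\Gamma$-invariant. So $V'\simeq H^0(T,\omega^{\sigma+1-\beta})$. Since $\omega^d$ has no base points, some $f\in R_d$ has no zero on $T$. The product $\prod_{\gamma\in\Gamma}\gamma^*f$ is an invariant element of $R_{\alpha+\beta-\sigma-1}$ with no zero on $T$. Multiplication by it gives the isomorphism $V'\simeq V$.

Next we choose $\eta'$. As $\Gamma$ acts freely on $S$, the $K[\Gamma]$-module $V_S$ is free of rank $\delta/|\Gamma|$. By Lemma~\ref{lem:base}, this rank is at least $\deg B=\dim V'_B$. A representation of dimension $b$ embeds in $K[\Gamma]^b$, so there is an equivariant injection $V'_B\to V_S$. Extend it by zero on $V'_S$. By Lemma~\ref{lem:interpolation}, applied to $X_{n',n}$, we can choose $\eta'$ so that this map is the composite of $\overline Y$ with the projection $V\to V_S$. Then $\overline Y$ is equivariant, and injective on $V'_B$.

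Finally we choose $\eta$. By Maschke's theorem, $\overline Y(V'_B)$ has a $\Gamma$-stable complement $V_1$ in $V$. We have
\[V'_B\oplus V_1\simeq V\simeq V'=V'_B\oplus V'_S\,,\]
so $V_1\simeq V'_S$ by comparing characters. By Lemma~\ref{lem:interpolation}, we can choose $\eta$ so that $\overline X$ maps $V'_S$ isomorphically onto $V_1$. For $\xi=(\eta,\eta')$, the map $G_\xi$ is invertible.
\end{proof}

\subsection{Classification of the curves of genus $g$}

\begin{theorem}\label{thm:main}
The values $I_j(C,\eps)$ determine the signature of $(C,\eps,x)$. Two curves $C,C'$ are isomorphic if and only if they have frames $\eps,\eps'$ with $I_j(C,\eps)=I_j(C',\eps')$ for all $j$.
\end{theorem}

\begin{proof}
Adding homogeneous components, we recover the polynomials $\Phi_{n,n'}(\xi^{(i)};c,\theta,z,\mu)$ from the values. Choose one whose degree in $\mu$ is maximal. By Proposition~\ref{prop:key}, this degree is $\delta$, and the leading coefficient is $\chi$ times a non-zero element of $K[c,\theta]$. Making it monic in $z$ gives $\chi$.

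Equal values thus give equal signatures, and Proposition~\ref{prop:signature}(1) shows that the curves are isomorphic. Conversely, an isomorphism transports any frame of $C$ to a frame of $C'$ with the same values.
\end{proof}

\begin{cor}\label{cor:forms}
Let $d_j$ be the weight of $I_j$. Two curves $C,C'$ are isomorphic if and only if there is $\rho\in K^\times$ such that $I_j(C')=\rho^{d_j}I_j(C)$ for all $j$. For $g\geq3$, the $I_j$ of positive weight define an injective morphism from $M_g$ to a weighted projective space with weights $O(g^{22})$.
\end{cor}

\begin{proof}
The lists $(\rho^{d_j}I_j(C))_j$ are exactly the lists of values at the normalized frames of $C$. Isomorphisms preserve normalized frames, so the first claim follows from Theorem~\ref{thm:main}.

Let $g\geq3$. By Lemma~\ref{lem:satake}, the $I_j$ of weight $d_j\leq0$ are constant and can be dropped. It remains to see that the others have no common zero. If they all vanished at $C$, then all the normalized frames of $C$ would give the same signature. By Proposition~\ref{prop:signature}(1), the finite group $\mathrm{Aut}(C)$ would act transitively on the generators of $\det R_1$, which is impossible.
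\end{proof}

\begin{rem}
The $I_j$ are defined over $\mathbb{Q}$. Applying Corollary~\ref{cor:forms} to the conjugates of $C$ under $\mathrm{Aut}(K)$, we obtain generators of the field of moduli of $C$. They are the Laurent monomials of weight $0$ in the non-zero $I_j(C)$.
\end{rem}

\section{Evaluation and reconstruction}\label{sec:algo}

\subsection{Evaluation of the invariants}

\begin{lemma}\label{lem:generation}
The space $R_3$ is spanned by the products of three elements of $R_1$ and by the transvectants of two elements of $R_1$. For $n\geq3$, we have $R_{n+1}=R_1R_n$.
\end{lemma}

\begin{proof}
For non-hyperelliptic curves, Max Noether's theorem states that $R_1$ generates $\bigoplus R_n$. For a hyperelliptic curve $v^2=f(w)$ with $\deg f=2g+2$, the space $R_n$ consists of the sections
\[\big(P(w)+vQ(w)\big)(dw/v)^n,\qquad\deg P\leq n(g-1),\quad\deg Q\leq n(g-1)-g-1\,.\]
We have $(w^idw/v,\,w^jdw/v)_1=(j-i)\,w^{i+j-1}v\,(dw/v)^3$. For $0\leq i<j\leq g-1$, the exponent $i+j-1$ takes all the values from $0$ to $2g-4$. Both claims follow.
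\end{proof}

\begin{theorem}\label{thm:eval}
From a presentation of $C$ with coefficients in a subfield $K_0\subset K$, one computes a frame $\eps$ and the values $I_j(C,\eps)$ with $g^{O(1)}$ operations in $K_0$.
\end{theorem}

\begin{proof}
An element of $R_n$ is determined by the first $n(2g-2)+1$ coefficients of its expansion. By Lemma~\ref{lem:generation} and linear algebra, we compute bases of $R_n$ for $3\leq n\leq a+\bar n$. Together with the given basis of $R_1$, they define the part of a frame on which the $I_j$ depend.

The covariants $s_0$, $s_1$, $X$, $y(q)X$ and $Y$ are obtained from these bases by $g^{O(1)}$ sums, products, derivations and determinants of size $g^{O(1)}$. By~\eqref{eq:numerators} and the definition of $\Pi_b$, no series has to be inverted. We perform these operations on truncated series in one or two variables, computing determinants without division~\cite{berkowitz}. Each derivation loses one order of precision, so a precision $g^{O(1)}$ is enough. Linear algebra then gives the matrix which defines $\mathcal{D}$. We can thus evaluate each polynomial of Definition~\ref{def:inv} at any point $(c,\theta,z,\mu)$.

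To separate the homogeneous components, replace $\eps_l$ by $\rho_l^{-1}\eps_l$ for each index $l$ in~\eqref{eq:indices}. The polynomial becomes a Laurent polynomial of degree $g^{O(1)}$ in at most $14$ variables, whose coefficients are the required values. We interpolate it on a grid of $g^{O(1)}$ points.
\end{proof}

The frame produced here need not be normalized. By Theorem~\ref{thm:main}, two outputs come from isomorphic curves exactly when they differ by factors $\prod\rho_n^{w_n}$, for a common choice of the $\rho_n\in K^\times$.

\subsection{Reconstruction of a curve}

\begin{theorem}\label{thm:rec}
Suppose that we are given the values $I_j(C,\eps)$ at some framed curve, and that they lie in $K_0\subset K$. One computes a polynomial $h\in K_0[z]$ of degree at most $\Delta=O(g^6)$ with $g^{O(1)}$ operations in $K_0$. For any root $z_0$ of $h$, one then computes equations for the tricanonical model of $C$ with $g^{O(1)}$ operations in $K_0(z_0)$.
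\end{theorem}

\begin{proof}
We compute $\chi$ as in the proof of Theorem~\ref{thm:main}, and then its squarefree part $\chi_0\in K_0(c)[\theta,z]$. These are computations with polynomials of degree $g^{O(1)}$ in a fixed number of variables. Let $\tau(c)$ be the leading coefficient of $\chi_0(c,\theta,0)$ as a polynomial in $\theta$. Up to sign, it is the product of the leading coefficients $\iota(y_g)$ of the roots $\iota(y)$ of $\chi_0$.

A search among $g^{O(1)}$ pairs of integers gives $(c_0,\theta_0)$ with the following properties: the coefficients of $\chi_0$ are regular at $c_0$, we have $\tau(c_0)\neq0$, and
\[h(z)=\chi_0(c_0,\theta_0,z)\]
is squarefree. Put $t=c-c_0$. By Hensel's lemma, each root $z_0$ of $h$ lifts to a root $\tilde y\in K_0(z_0)[[t,\theta-\theta_0]]$ of $\chi_0$.

Let $\Omega$ be an algebraic closure of $K((t))$. Over the integral domain $\Omega[[\theta-\theta_0]]$, the polynomial $\chi_0$ is a product of factors $z-\iota(y)$, where $\iota:K(C)\to\Omega$ sends $x$ to $c_0+t$. So $\tilde y=\iota(y)$ for one such $\iota$. In particular
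\[\tilde y=\sum_{i=0}^g\tilde y_i\theta^i\qquad\text{with }\tilde y_i\in K_0(z_0)[[t]]\,,\]
and it suffices to carry out the lifting modulo $(\theta-\theta_0)^{g+1}$. All the roots of $\chi_0$ arise in this way. The product of their leading coefficients is the unit $\pm\tau(c_0+t)$ of $K[[t]]$, so $\tilde y_g$ is a unit.

The equation $\sum\tilde y_i\,d^i\phi/dt^i=0$ therefore has a basis of solutions $\phi_1,\ldots,\phi_g\in K_0(z_0)[[t]]$, which we compute term by term. The constants of $\Omega$ are $K$, so these solutions span $\iota(R_1/dx)$. By Lemma~\ref{lem:field}, $\iota$ maps $K(C)$ into $K((t))$. It is thus the expansion at a point of $C$ with local parameter $x-c_0$, and $\phi_1dt,\ldots,\phi_gdt$ is a presentation of $C$.

We compute this presentation to precision $12g$. Lemma~\ref{lem:generation} gives a basis of $R_3$, and linear algebra gives the quadratic relations between its elements. They define the tricanonical model, because a curve embedded by a complete linear series of degree at least $2g+2$ is cut out by quadrics.
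\end{proof}

\begin{rem}
These are complexity bounds for growing $g$. We have not optimized the exponents or implemented the algorithms, and in genus at most $4$ the invariants surveyed in~\cite{survey} are far smaller.

We count field operations, and the integers $\xi^{(i)}$ have exponentially many digits. The proofs work for any polynomial-length list of integer points with the property of Lemma~\ref{lem:test}. Heintz and Schnorr~\cite{HS} show that most lists of suitable polynomial length, with coordinates in a suitable polynomial range, detect every non-zero polynomial of polynomial degree and circuit size. Such lists can be used instead, at the price of a random choice made once for each genus.
\end{rem}

\section{Lower bounds on the weights}\label{sec:lower}

\begin{prop}\label{prop:lower}
Let $g\geq3$.
\begin{enumerate}
\item A set of Teichm\"uller modular forms of positive weight with no common zero on $M_g$ contains a form of weight at least $2g+1$.
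\item A set of homogeneous generators of the algebra of Teichm\"uller modular forms contains a form of weight at least $\exp\big((1+o(1))\sqrt{2g\log g}\big)$, as $g\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $l\geq3$ be odd, and let $C_l$ be the curve $v^2=w^l+1$, of genus $(l-1)/2$. Let $\zeta$ be a primitive $l$-th root of unity. The automorphism $w\mapsto\zeta w$ fixes the point at infinity, and multiplies $w^idw/v$ by $\zeta^{i+1}$. It acts on $\det H^0(C_l,\omega)$ by $\zeta^{(l^2-1)/8}$, which has order $l$. Hence a form which is non-zero at $C_{2g+1}$ has weight divisible by $2g+1$. This proves (1).

Let $l_1<\dots<l_v$ be the first odd primes, with $v$ maximal subject to $\sum(l_i-1)/2<g$. Attach the curves $C_{l_i}$, by their points at infinity, to distinct points of a smooth curve of genus $g-\sum(l_i-1)/2$. We obtain a stable curve of genus $g$. For each $i$, it has an automorphism which acts on the fibre of $\lambda_1$ with order $l_i$. By Lemma~\ref{lem:satake}, some generator of positive weight is non-zero at this curve. Its weight is divisible by $l_1\cdots l_v$. The prime number theorem gives $l_v\sim\sqrt{2g\log g}$ and $\log(l_1\cdots l_v)\sim l_v$.
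\end{proof}

\appendix
\section{Covariant table}

Table~\ref{tab:cov} summarizes the construction of Section~\ref{sec:main}. For a covariant function, the weight is that of its numerator.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Name & Definition & Order or level & Weights\\
\hline
$s_0$ & $W_3^{k^2}$ & order $\sigma=O(g^5)$ & $O(g^3)$\\
$s_1$ & $W_{(5k+1)/2}$ & order $\sigma$ & $O(g^3)$\\
$J$ & $\sigma^{-1}(s_0,s_1)_1$ & order $2\sigma+1$ & $O(g^3)$\\
\hline
$y$ & Equation~\eqref{eq:y} & level $g(2g+1)$ & $O(g^5)$\\
$E_{n,i}$ & $\det\big(f_j^{[l]}(q)\big)$, row $i$ replaced by $(f_j(p))$ & level $r_n(n+2r_n)$ & $O(g^{15})$\\
$u$ & $U_m(p,q)/dx(q)^{b_m}$ & level $b_m$ & $O(g^{15})$\\
\hline
$\Pi_b$ & $s_0^iJ^j$, for $b=a,\alpha,\beta$ & order $b=O(g^{17})$ & $O(g^{15})$\\
$X,\,Y$ & Equation~\eqref{eq:X} & order $(\alpha,\beta)$ & $O(g^{15})$\\
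\hline
$\Phi_{n,n'}$ & Equation~\eqref{eq:Phi} & invariant & $O(g^{22})$\\
\hline
\end{tabular}
\medskip
\caption{Covariants used to define $I_1,\ldots,I_N$}
\label{tab:cov}
\end{table}

\end{document}
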